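\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\oM}{\overline{M}}
\newcommand{\oU}{\overline{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}

\title[Log canonical and stable pair compactifications]{Log canonical compactifications dominate stable pair compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
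We show that the log canonical compactification of the moduli space $M(r,n)$ of $n$ hyperplanes in $\bP^{r-1}$ is the log canonical modification of the normalized stable pair compactification, for all $r$ and $n$. In particular it carries a family of stable hyperplane arrangements and maps to every GIT compactification, which answers a question of Keel and Tevelev. This is a case of a general theorem. If a projective log canonical pair carries a log smooth family of stable pairs away from its reduced boundary, then the moduli map is everywhere defined, and the log canonical divisor is nef (or ample) as soon as it is nef (or ample) over the moduli space. The main tool is an Arakelov inequality for curves contained in the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $M(r,n)$, $2\le r\le n-2$, be the moduli space of $n$ ordered hyperplanes in general position in $\bP^{r-1}$. It has two natural compactifications. One is the main component $\oM^m(r,n)$ of the moduli space of stable hyperplane arrangements, which is Kapranov's Chow quotient \cite{Kap93,HKT06}. The other is the log canonical compactification $\oM^{lc}(r,n)$, which depends only on the abstract variety $M(r,n)$.

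For $r=2$ both are $\oM_{0,n}$, but in general they differ. Keel and Tevelev asked what $\oM^{lc}(r,n)$ is, and left open whether it even maps to the GIT quotients \cite[\S1]{KT06}. Schock suggested it as a replacement for $\oM^m(r,n)$ in intersection theory \cite[\S1.3]{Sch20}. Here we determine the relation between the two spaces. Our argument uses nothing special about hyperplanes, and applies to moduli of log smooth stable pairs of any dimension.

\subsection{Summary of results}

\subsubsection{Hyperplane arrangements}
We prove (Theorem \ref{Arrangements}) that for all $(r,n)$ the identity of $M(r,n)$ extends to a morphism
\[
\oM^{lc}(r,n)\to\oM^m(r,n),
\]
which is the log canonical modification of the normalization of $\oM^m(r,n)$. Thus $\oM^{lc}(r,n)$ is determined locally by the singularities of the Chow quotient and its boundary. It carries a family of stable hyperplane arrangements, and it dominates every GIT compactification.

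\subsubsection{Moduli of stable pairs}
Let $U$ be a smooth variety with a log smooth family of stable pairs whose moduli map is quasi-finite, and let $\oU$ be its normalized stable pair compactification. We prove the following (Theorem \ref{Compactifications}).
\begin{enumerate}
\item Every compactification of $U$ with log canonical singularities dominates $\oU$.
\item The log canonical compactification of $U$ and the log canonical modification of $\oU$ are the same thing.
\item In particular, if $\oU$ with its boundary $B$ is log canonical, then $K_{\oU}+B$ is ample.
\end{enumerate}
The space in (2) exists if $U$ is affine, or if $K_{\oU}+B$ is $\bQ$-Cartier. For arbitrary $U$ its existence amounts to finite generation of the log canonical ring, which we do not prove (see Remark \ref{Existence}).

\subsubsection{Birational geometry}
These statements follow from two theorems in Section \ref{Birational}, which allow any log canonical base and any amount of variation. The moduli map is a morphism, and it factors through every log Calabi--Yau fibration (Theorem \ref{Descent}). The log canonical divisor is nef, or ample, if and only if it is so relative to the moduli map (Theorem \ref{Positivity}).

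\subsubsection{An inequality on the boundary}
The main step is Theorem \ref{Arakelov}. It bounds the degree of the CM class on a \emph{boundary divisor} by the degree of the log canonical class of that divisor. The fibers there can be arbitrarily degenerate and need not be equisingular, so we do not work with them directly. In Section \ref{Hodge} we estimate a Higgs field on the interior, and in Section \ref{Boundary} we carry the estimate to the boundary using plurisubharmonic functions.

\subsection{Earlier work}

\subsubsection{Known log canonical compactifications}
The normalization of $\oM^m(r,n)$ is the log canonical compactification for $r=2$, for $(3,6)$ \cite{Lux08,Sch20}, for $(3,7)$ \cite{Cor21} and for $(3,8)$ \cite{CL22}. It is not log canonical for $(3,n)$ with $n\ge9$, or $(4,n)$ with $n\ge8$ \cite{KT06}. Hacking, Keel and Tevelev showed that the stable pair compactification of the space of marked cubic surfaces is a log crepant blowup of the log canonical one \cite{HKT09}. (Their pairs are log smooth only on a proper open subset of that space, so this is consistent with our results.) The positive results all rest on an explicit description of the boundary.

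\subsubsection{Hyperbolicity}
The base of a smooth family of canonically polarized varieties of maximal variation is of log general type, by Viehweg--Zuo \cite{VZ02} and Campana--P\u aun \cite{CP19}. This was extended to fibers of general type in \cite{PS17}, to log smooth pairs in \cite{WW23}, and to moduli stacks of klt pairs in \cite{CMZ26}. For bases of dimension at most three, Kebekus and Kov\'acs showed that the fibration produced by the minimal model program factors the moduli map birationally \cite{KK10}. These are birational statements, whereas ours are biregular. For families of curves over the complement of a normal crossings divisor, the extension of the moduli map is due to de Jong and Oort \cite{dJO97}.

\subsubsection{Methods}
Arakelov inequalities for curves meeting the interior are well studied; see \cite{MVZ06,She26}. Our Higgs bundle is that of Viehweg and Zuo \cite{VZ02}, built with Viehweg's fiber product trick. The passage from curves to divisors uses \cite{CP19}. Taking suprema over small balls in Section \ref{Boundary} is a device of Kiselman and Demailly; see \cite{Dem92}. The idea that hyperbolicity of boundary strata forces positivity of the log canonical divisor appears in \cite{HKT09,LZ17,Sva19}.

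\section{Families and pairs}\label{Setup}

This section fixes notation and states the known results that we use. We work over $\bC$, and boundaries are effective $\bQ$-divisors. We write lc, dlt and snc as in \cite{Kol13}, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A \emph{contraction} is a projective morphism $g:Y\to Z$ with $g_*\cO_Y=\cO_Z$.

\subsection{Families}

\begin{definition}
A \emph{log smooth stable family} over a smooth variety $U$ is a smooth projective morphism $f:X\to U$ with connected fibers of dimension $\nu\ge1$, together with a $\bQ$-divisor $D$ with coefficients in $(0,1]$. We require that $\Supp D$ is snc with all strata smooth over $U$, and that $K_{X/U}+D$ is $f$-ample. We put $v=(K_{X_u}+D_u)^\nu$.
\end{definition}

\begin{definition}
A \emph{family over a pair} $(Y,\Gamma)$ is a log smooth stable family over a smooth dense open set $U\subset Y\setminus\fl{\Gamma}$ which meets every prime divisor not contained in $\fl{\Gamma}$.
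\end{definition}

Suppose $(W,\Gamma_W)$ is birational to $(Y,\Gamma)$, and every prime divisor of $W$ outside $\fl{\Gamma_W}$ is also a divisor of $Y$ outside $\fl{\Gamma}$. Then a family over $(Y,\Gamma)$ induces one over $(W,\Gamma_W)$.

\subsubsection{Moduli}\label{Moduli}
Stable pairs with given dimension, volume and marked coefficients form a proper Deligne--Mumford stack with projective coarse space $\SP$ \cite[Theorem 8.2]{Kol23}. Let $\varphi:U\to\SP$ be the moduli map.

Let $W\supset U$ be a normal projective variety. By properness, there are a generically finite surjection $p:Y'\to W$ from a smooth projective variety and a stable family $f':(X',D')\to Y'$ which generically agrees with the pullback of $f$. The morphism $f'$ is flat with reduced fibers, $X'$ is normal, and $K_{X'/Y'}+D'$ is $\bQ$-Cartier and $f'$-ample. For every prime divisor $P'\subset Y'$, the pair $(X',D'+f'^*P')$ is lc over the generic point of $P'$.

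\subsubsection{The CM class}\label{CM}
There is an ample $\bQ$-Cartier class $\lambda$ on $\SP$ whose pullback to $Y'$ is $f'_*\big((K_{X'/Y'}+D')^{\nu+1}\big)$ \cite[Theorem 1.2]{PX17}. The map $\varphi$ is defined on $W$ outside codimension two, so $\varphi^*\lambda$ extends to a Weil $\bQ$-divisor class $\lambda_W$. We have
\[
p_*f'_*\big((K_{X'/Y'}+D')^{\nu+1}\big)=(\deg p)\,\lambda_W .
\]

\subsection{Hodge theory}\label{HodgeFacts}
Let $(\cH,\theta)$ be the Higgs bundle of a polarized variation of Hodge structure, with its Hodge metric. We use two facts; see \cite{Sch73}.

\subsubsection{Curvature}\label{Curvature}
Let $\mathcal A$ be a Hermitian holomorphic vector bundle with $\frac{i}{2\pi}\Theta_{\mathcal A}\le\gamma\otimes\mathrm{Id}$ for a real $(1,1)$-form $\gamma$. If $e$ is a nowhere zero holomorphic section of $\cH\otimes\mathcal A$, then
\[
dd^c\log|e|^2\ge-\gamma-\tfrac1{2\pi}Q_e,
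\]
where $Q_e$ is the $(1,1)$-form of the Hermitian form $\zeta\mapsto|\theta_\zeta e|^2/|e|^2$. This follows from Griffiths' formula $\langle\Theta_{\cH}(\zeta,\bar\zeta)e,e\rangle=|\theta_\zeta e|^2-|\theta_\zeta^*e|^2$.

\subsubsection{Growth}\label{Growth}
On $\Delta^*\times\Delta^{d-1}$ with coordinates $t,z_2,\dots,z_d$, the Higgs field is bounded with respect to the Poincar\'e metric. So the operators $\theta_{t\partial_t}$ and $\theta_{\partial_{z_i}}$ are bounded near the origin.

\subsection{Minimal models}

\subsubsection{Dlt modifications}
An lc pair $(Y,\Gamma)$ has a crepant projective birational model $(W,\Gamma_W)$ which is $\bQ$-factorial and dlt, with all exceptional divisors in $\fl{\Gamma_W}$. Any given lc center of $(Y,\Gamma)$ can be made the image of a component of $\fl{\Gamma_W}$ \cite[\S1.4]{Kol13}.

\subsubsection{Local structure}\label{Local}
Let $(W,\Gamma)$ be $\bQ$-factorial and dlt, and let $E$ be a component of $\fl{\Gamma}$. Then $E$ is normal and $(K_W+\Gamma)|_E=K_E+\Gamma_E$ with $(E,\Gamma_E)$ lc. At a general point of a prime divisor $T\subset E$, one of the following holds (\cite[Proposition 3.9]{Sho93}, \cite[\S4.2]{Kol13}).
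\begin{enumerate}
\item $(W,\fl{\Gamma})$ is snc with two branches, and $T$ has coefficient $1$ in $\Gamma_E$.
\item $(W,\fl{\Gamma})$ is analytically the quotient of $(\bC^d,\{z_1=0\})$ by a cyclic group of order $q\ge1$, acting diagonally on $z_1,z_2$ by faithful characters. The coefficient of $T$ in $\Gamma_E$ is at least $1-1/q$.
\end{enumerate}

\subsubsection{A terminating program}\label{Birkar}
Let $(W,\Gamma)$ be $\bQ$-factorial and dlt, and let $W\to Z$ be a contraction with $K_W+\Gamma\sim_{\bQ,Z}0$. If $0\le E\le\Gamma$ is a $\bQ$-divisor, then any $(K_W+\Gamma-E)$-minimal model program over $Z$ with scaling of an ample divisor terminates \cite[Theorem 1.1]{Bir12}.

\subsubsection{Semiampleness}\label{Fujino}
Let $(Y,\Gamma)$ be projective and lc. If $K_Y+\Gamma$ is nef, and is big on $Y$ and on every lc center, then it is semiample \cite[Theorem 1.5]{Fuj16}.

\subsection{Orbifold cotangent bundles}
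Let $(E,\Gamma_E)$ be a pair of dimension $e\ge1$. Let $u:C\to E$ be a map from a smooth projective curve which avoids the singularities of $E$ and of $\Supp\Gamma_E$, and whose image is not in $\Supp\Gamma_E$. If $u$ is sufficiently ramified over $\Gamma_E$, there is a bundle $\Omega_u(E,\Gamma_E)\supset u^*\Omega_E$ of degree $\deg u^*(K_E+\Gamma_E)$. Near a component $\{w_1=0\}$ of coefficient $a$, it is generated by $w_1^{-a}dw_1,dw_2,\dots,dw_e$. Its formation commutes with finite covers of $C$.

\begin{lemma}\label{CP}
Let $(E,\Gamma_E)$ be projective and lc with $K_E+\Gamma_E$ nef, and let $H$ be an ample $\bQ$-divisor. There is a map $u$ as above such that $u_*[C]$ is a positive multiple of $H^{e-1}$ and $\Omega_u(E,\Gamma_E)$ is nef. We may choose $u(C)$ to avoid a given closed set of codimension two, and not to lie in a given proper closed set.
\end{lemma}

\begin{proof}
Take a log resolution $E'\to E$, with boundary $\Gamma'$ the strict transform of $\Gamma_E$ plus the reduced exceptional divisor. Then $K_{E'}+\Gamma'$ is pseudoeffective. By \cite[Theorem 1.3]{CP19}, every quotient of the orbifold cotangent bundle of $(E',\Gamma')$ on an adapted cover has nonnegative degree on the pullback of any movable class. We apply this to the pullback of $H^{e-1}$, on which exceptional divisors have degree zero.

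Let $\widetilde E$ be the normalization of $E$ in the adapted cover. The induced reflexive sheaf on $\widetilde E$ has $\mu_{\min}\ge0$ for the pullback of $H$. By the restriction theorem \cite[Theorem 7.1.1]{HL10}, so does its restriction to a general complete intersection curve $C\subset\widetilde E$ of high degree. This restriction is $\Omega_u(E,\Gamma_E)$.
\end{proof}

\section{Hodge-theoretic estimates}\label{Hodge}

Fix a normal projective variety $W$ of dimension $d$, a reduced divisor $B$, and a family $f:(X,D)\to U$ over $(W,B)$. Below $m$ runs through the large multiples of a fixed, sufficiently divisible integer.

\begin{proposition}\label{Estimates}
For each $m$ there are a $\bQ$-divisor $\Lambda_m=\sum a_PP$ on $W$, a dense open set $U^\circ\subset U\setminus\Supp\Lambda_m$, a polarized variation of Hodge structure of weight $N=N_m$ on $U^\circ$, and a nowhere zero section $\omega$ of $\cH^{N,0}$, with the following properties.
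\begin{enumerate}
\item As $m\to\infty$,
\[
N_m=\frac{\nu v}{\nu!}\,m^\nu+O(m^{\nu-1}),\qquad
\Lambda_m\sim_\bQ\frac{m^\nu}{(\nu+1)!}\,\lambda_W+O(m^{\nu-1}).
\]
The last error term is a combination of finitely many fixed divisors.
\item Put $\omega_k=\theta^k\omega\in\cH\otimes\Omega_{U^\circ}^{\otimes k}$, and measure it in a local frame of $\Omega_W(\log B)$. Near a general point of a prime divisor $P=\{t=0\}$, there is a constant $C_0$ such that
\[
|\omega|^2\ge C_0^{-1}|t|^{2a_P},\qquad
|\omega_k|^2\le
\begin{cases}
C_0|t|^{2a_P},&P\not\subset B,\\
C_0|t|^{2a_P}\big|\log|t|\big|^{N},&P\subset B,
\end{cases}
\]
for all $k\ge0$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{Estimates}}

\subsubsection{The divisor $\Lambda_m$}
Take $p:Y'\to W$ and $f'$ as in Section \ref{Moduli}, and put $L'=K_{X'/Y'}+D'$. Define
\[
\mathcal V=f_*\cO_X\big(m(K_{X/U}+D)-\fl{D}\big),\qquad
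\mathcal V'=f'_*\big(\mathcal I_{\fl{D'}}\otimes\cO_{X'}(mL')\big).
\]
Let $s_1,\dots,s_\rho$ be a basis of $\mathcal V$ at the generic point. It is also a basis of $\mathcal V'$ at the generic point, so $s_1\wedge\dots\wedge s_\rho$ has a divisor $\Lambda'$ on $Y'$, of class $c_1(\mathcal V')$. Set
\[
N=\nu\rho,\qquad \Lambda_m=\frac{p_*\Lambda'}{m\deg p}.
\]
For large $m$ the higher direct images vanish. By Riemann--Roch \cite[Theorem 18.3]{Ful98}, $\rho$ and $c_1(\mathcal V')$ are then polynomials in $m$, with leading terms $vm^\nu/\nu!$ and $f'_*(L'^{\nu+1})m^{\nu+1}/(\nu+1)!$. With Section \ref{CM}, this proves (1).

\subsubsection{The variation of Hodge structure}
Let $X^\rho\to U$ be the $\rho$-fold fiber power, of relative dimension $N$. Let $G=\sum G_i$ be the sum of the pullbacks of $\Supp D$, and put $\cL=\Omega^N_{X^\rho/U}(\log G)$. Since $mD-\fl{D}\le(m-1)\Supp D$, the determinant
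\[
s=\det\big(s_i(x_j)\big)
\]
is a section of $\cL^m(-G)$ over a dense open subset of $U$.

Choose finitely many rational functions on $X^\rho$ so that each $G_i$ is everywhere locally defined by one of them. Adjoin to the function field $m$th roots of these functions and of $s$, normalize, and resolve. We obtain a generically finite projective morphism $\pi:\cZ\to X^\rho$ with $\cZ$ smooth. Choose $U^\circ$ so small that it misses $\Supp\Lambda_m$, the $s_i$ are a basis of $\mathcal V$ on it, $\cZ$ is smooth over it, and $\pi$ is generically finite on every component of every fiber.

Locally on $\cZ$, an equation $z_i$ of $G_i$ is $w_i^m$ for a holomorphic function $w_i$, and
\begin{equation}\label{root}
s^{1/m}=h\cdot\prod w_i\cdot(\text{a generator of }\cL)
\end{equation}
with $h$ holomorphic over $U^\circ$. As $dz_i/z_i=m\,dw_i/w_i$, multiplication by $s^{1/m}$ defines maps
\begin{equation}\label{maps}
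\pi^*\big(\Omega^j_{X^\rho}(\log G)\otimes\cL^{-1}\big)\to\Omega^j_{\cZ}
\end{equation}
over $U^\circ$, and likewise for relative forms.

Let $\cH$ be the Higgs bundle of the primitive degree $N$ cohomology of $\cZ$ over $U^\circ$, for a K\"ahler form $g_\cZ$ coming from a projective embedding. Let $\omega=s^{1/m}$; this is the image of $1\in\Omega^N_{X^\rho/U}(\log G)\otimes\cL^{-1}=\cO$. Up to a constant factor,
\begin{equation}\label{norm}
|\omega|^2(u)=\int_{X^\rho_u}|s|^{2/m}.
\end{equation}

\subsubsection{The size of $\omega$}\label{Size}
Let $P'=\{t'=0\}$ be a prime divisor of $Y'$ dominating $P$, with ramification index $e$. Let $s'_1,\dots,s'_\rho$ be a basis of $\mathcal V'$ at its generic point. Then $s=b'\det(s'_i(x_j))$, where $\ord_{P'}b'$ is the coefficient of $P'$ in $\Lambda'$. We claim that near a general point of $P'$, the function
\[
J(y)=\int_{(X'_y)^\rho}\big|\det(s'_i(x_j))\big|^{2/m}
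\]
satisfies $C_0^{-1}\le J\le C_0|\log|t'||^N$.

For the lower bound, note that $\fl{D'}$ has no component over $P'$. So a section of $\mathcal V'$ which vanishes on $f'^*P'$ is divisible by $t'$ in $\mathcal V'$. Hence the $s'_i$ remain linearly independent on a general fiber over $P'$. That fiber is reduced, so the determinant is nonzero at some tuple of smooth points of $f'$ outside $D'$. Integrating over a neighborhood of this tuple gives the bound.

For the upper bound, expand the determinant. Since $2/m\le1$, it suffices to show $\int_{X'_y}|s'_i|^{2/m}=O(|\log|t'||^\nu)$. Take a log resolution of $(X',D'+f'^*P')$. Over a general point of $P'$ it has local coordinates $x_0,\dots,x_l$, $y_1,\dots,y_{\nu-l}$, together with coordinates along $P'$, such that $t'=\prod x_j^{c_j}$. The integrand is at most a constant times
\[
\Big|\frac{dx_1}{x_1}\cdots\frac{dx_l}{x_l}\Big|^2\prod_j|y_j|^{-2\gamma_j}|dy_j|^2,\qquad\gamma_j<1.
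\]
Indeed, $s_i'^{1/m}\wedge dt'/t'$ has poles of order at most one because the pair is lc. Its horizontal poles have order less than one because $(X_u,(1-\frac1m)\Supp D_u)$ is klt. The integral of this form over a fiber is $O(|\log|t'||^l)$, which proves the claim.

By \eqref{norm}, $|\omega|^2$ has order $|t|^{2\ord_{P'}(b')/me}$, up to the logarithmic factor. As $|\omega|^2$ is a function on $U^\circ$, the number $\ord_{P'}(b')/me$ is independent of $P'$, and so equals $a_P$. This gives the lower bound in (2), and the upper bound for $k=0$ and $P\subset B$. For $P\subset B$ and $k>0$, apply Section \ref{Growth}.

\subsubsection{Divisors meeting the interior}
Let $P\not\subset B$, and let $u_0\in P\cap U$ be general. Using a local basis of $\mathcal V$, write $s=bs^\circ$, with $b$ a rational function and $s^\circ$ a section of $\cL^m(-G)$ which is nonzero on the fiber over $u_0$. The integral of $|s^\circ|^{2/m}$ over the fibers is bounded above and below near $u_0$. Comparing with Section \ref{Size}, $|b|^{2/m}$ is comparable to $|t|^{2a_P}$. It remains to show that
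\begin{equation}\label{interior}
|\theta_{\xi_1}\cdots\theta_{\xi_k}\omega|^2\le C_0|b|^{2/m}
\end{equation}
for holomorphic vector fields $\xi_1,\dots,\xi_k$ near $u_0$. The point is that $\cZ$ may degenerate over $P$, although $(X^\rho,G)$ does not.

The Higgs field is the connecting homomorphism for the filtration of $\Omega^j_\cZ$ by degree in the base directions. The maps \eqref{maps} respect these filtrations. On $X^\rho$, the connecting homomorphism is contraction with the Kodaira--Spencer class of $(X^\rho,G)$. Represent these classes by $(0,1)$-forms $\kappa_1,\dots,\kappa_k$ with values in $T_{X^\rho/U}(-\log G)$, smooth over a full neighborhood of $u_0$. Then $\theta_{\xi_1}\cdots\theta_{\xi_k}\omega$ is represented on $\cZ_u$, up to sign, by the $\bar\partial$-closed form
\[
\alpha=s^{1/m}\,\pi^*\big((\kappa_1\wedge\dots\wedge\kappa_k)\lrcorner\,1\big).
\]
By \eqref{root}, $\alpha$ is $h$ times a polynomial in the $w_i$, the $dw_i$, and pullbacks of smooth forms. Moreover $|h|\le C_0|b|^{1/m}$.

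Let $g_X$ be a K\"ahler form on $X^\rho$, and let $\|\sigma_i\|$ be a smooth norm of the section defining $G_i$. For small $\epsilon_0>0$, the form
\[
g_0=\pi^*\Big(g_X+\epsilon_0\,dd^c\sum\|\sigma_i\|^{2/m}\Big)
\]
is smooth and closed. Over a neighborhood of $u_0$, it dominates a fixed positive multiple of $\pi^*g_X+\sum i\,dw_i\wedge d\bar w_i$ in each of finitely many coordinate patches of $X^\rho$. So for the K\"ahler form $g_\epsilon=g_0+\epsilon g_\cZ$ we have $|\alpha|_{g_\epsilon}\le C_0|b|^{1/m}$, uniformly in $u$ and $\epsilon>0$.

The class of $g_\epsilon$ on the fibers is flat of type $(1,1)$. Cup product with it therefore commutes with $\theta$, and it kills $\omega$ for degree reasons. Hence $[\alpha]$ is primitive for $g_\epsilon$. The Hodge norm of a primitive class is computed by the intersection form, so it equals the $L^2$ norm of the $g_\epsilon$-harmonic representative, up to a universal constant. The harmonic representative minimizes the $L^2$ norm, so
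\[
|[\alpha]|^2\le C_0|b|^{2/m}\int_{\cZ_u}g_\epsilon^N.
\]
The last integral is independent of $u$. This proves \eqref{interior}, and completes the proof of the proposition. \qed

\section{An Arakelov inequality on the boundary}\label{Boundary}

\begin{theorem}\label{Arakelov}
Let $(W,\Gamma)$ be a projective $\bQ$-factorial dlt pair with a family over it. Let $E$ be either $W$ or a component of $\fl{\Gamma}$. Suppose that $e=\dim E\ge1$ and that $(K_W+\Gamma)|_E$ is nef. Then for every ample $\bQ$-divisor $H$ on $E$,
\[
\lambda_W|_E\cdot H^{e-1}\le\nu(\nu+1)v\;(K_W+\Gamma)|_E\cdot H^{e-1}.
\]
\end{theorem}

We put $B=\fl{\Gamma}$ and use the notation of Proposition \ref{Estimates}. We first prove an inequality for a single curve.

\subsection{Admissible curves}
Let $W^{snc}$ be the open set where $(W,B)$ is snc. A \emph{chart} is a finite holomorphic map from an open set $V\subset\bC^d$ onto an open subset of $W$, \'etale in codimension one, such that the preimage of $B$ is a union of coordinate hyperplanes. Charts are local isomorphisms over $W^{snc}$.

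A map $u:C\to W$ from a smooth projective curve is \emph{admissible} if its image meets $W^{snc}$ and it lifts locally to charts. Fix such lifts. The pullbacks of the logarithmic cotangent bundles of the charts glue to a vector bundle $\Omega_u$ on $C$, equal to $u^*\Omega_W(\log B)$ over $W^{snc}$. The image of $u$ is allowed to lie in $B$.

Choose a closed set $\Sigma_m\supset W\setminus W^{snc}$ of codimension at least two with the following property. Every point outside $\Sigma_m$ either lies in $U^\circ$, or is a smooth point of a divisorial component of $W\setminus U^\circ$, lying on no other component, at which Proposition \ref{Estimates}(2) holds.

\begin{proposition}\label{Curve}
If $u$ is admissible and $u(C)\not\subset\Sigma_m$, then
\[
\deg u^*\Lambda_m\le N_m\max\big(0,\mu_{\max}(\Omega_u)\big).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{Curve}}

\subsubsection{Metrics}
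Fix $\mu>\max(0,\mu_{\max}(\Omega_u))$ and a volume form $\eta$ on $C$ with $\int\eta=\mu$. There is a Hermitian metric $h$ on $\Omega_u$ with $\frac i{2\pi}\Theta_h\le\eta\otimes\mathrm{Id}$. To see this, filter $\Omega_u$ with stable quotients of slope at most $\mu_{\max}$, and give these their Narasimhan--Seshadri metrics. Then split the filtration smoothly and rescale the pieces so that the second fundamental forms are small.

Choose smooth metrics on the $\bQ$-line bundles $u^*\cO(B)$ and $u^*\cO(\Lambda_m)$, with curvature forms $\beta$ and $\ell$. Choose $K>0$ with $\beta\le K\eta$.

Cover $C$ by finitely many discs $C_j$ with lifts $u_j:C_j\to V_j$, such that the closures of the pairwise overlaps avoid the finite set $u^{-1}(\Sigma_m)$. We take all data to extend to slightly larger discs and charts. On $V_j$, let $\sigma_j=z_1\cdots z_l$ be the equation of $B$, and let $\tau_j$ be a multivalued equation of $\Lambda_m$. These determine frames of the two line bundles over $C_j$, and hence weights $b_j,l_j$ with $dd^cb_j=\beta$ and $dd^cl_j=\ell$. For $(x,y)\in C_j\times V_j$ put
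\[
\|\sigma\|^2=|\sigma_j(y)|^2e^{-b_j(x)},\qquad\|\tau\|^2=|\tau_j(y)|^2e^{-l_j(x)}.
\]
The frame $dz_1/z_1,\dots,dz_l/z_l,dz_{l+1},\dots,dz_d$ trivializes both $\Omega_{V_j}(\log B)$ and $\Omega_u|_{C_j}$. So we can measure $\omega_k(y)$ using $h(x)$.

\subsubsection{A plurisubharmonic function}
Let $0<\delta<1$ and $c>0$. For $y$ over $U^\circ$ define
\[
\Psi_j(x,y)=\log\Big(\|\tau\|^{-2}\sum_{k=0}^Nc^k\,\|\sigma\|^{2(N+1-k)\delta}\,|\omega_k(y)|^2_{h(x)}\Big).
\]
Locally this is $\log|e|^2$, where $e=(\tau_j^{-1}\sigma_j^{(N+1-k)\delta}\omega_k)_k$ is a holomorphic section of $\cH\otimes\bigoplus_k\Omega_u^{\otimes k}$. The $k$th summand of the second factor has the metric $c^ke^{l_j-(N+1-k)\delta b_j}h^{\otimes k}$, which depends only on $x$. Its curvature is at most
\[
\gamma=\big(N+(N+1)K\delta\big)\eta-\ell .
\]

For a tangent vector $\zeta$ at $y$ we have $|\theta_\zeta\omega_k|\le|\zeta|_h|\omega_{k+1}|$, and $\omega_{N+1}=0$. Shifting the index in the sum gives
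\[
|\theta_\zeta e|^2\le c^{-1}\|\sigma\|^{2\delta}|\zeta|_h^2\,|e|^2 .
\]
Put $q_j(y)=|y|^2+\sum_{i\le l}|z_i|^{2\delta}$. Since $\|\sigma\|^{2\delta}=O(|z_i|^{2\delta})$ for each $i\le l$, the form $\frac1{2\pi}\|\sigma\|^{2\delta}|\zeta|^2_h$ is at most $K_\delta\,dd^cq_j$, with $K_\delta$ independent of $c$. Choose $g_j$ on $C_j$ with $dd^cg_j=\gamma$. By Section \ref{Curvature},
\[
\psi_j=\Psi_j+c^{-1}K_\delta\,q_j(y)+g_j(x)
\]
is plurisubharmonic where it is defined.

By Proposition \ref{Estimates}(2), $\psi_j$ is locally bounded above at all points with $y$ outside $\Sigma_m$. Indeed, along $B$ every term contains at least the factor $\|\sigma\|^{2\delta}$, which absorbs the logarithm. So $\psi_j$ extends plurisubharmonically across these points. It then extends across the remaining set, which has codimension at least two. Thus $\psi_j$ is plurisubharmonic on all of $C_j\times V_j$.

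\subsubsection{Suprema over balls}
The function $\psi_j$ may be $-\infty$ along the graph of $u_j$, so we cannot simply restrict it. For small $r>0$ put
\[
M_j(x,r)=\sup_{|y-u_j(x)|\le r}\psi_j(x,y)-g_j(x).
\]
This is locally bounded in $x$, satisfies $dd^cM_j+\gamma\ge0$, and is convex and nondecreasing in $\log r$.

If $u(x)\notin\Sigma_m$, the term $k=0$ and the lower bound in Proposition \ref{Estimates}(2) give
\[
M_j(x,r)\ge2(N+1)\delta\log r-O(1).
\]
By convexity, for any $A>1$ the difference $M_j(x,Ar)-M_j(x,r)$ then decreases, as $r\to0$, to a limit which is at most $2(N+1)\delta\log A$.

Now let $x\in C_j\cap C_k$. The change of charts is biholomorphic near $u_j(x)$, and bi-Lipschitz with a constant $A>1$ depending only on the charts. The transition functions of $\Omega_W(\log B)$, $\cO(B)$ and $\cO(\Lambda_m)$ at $y$ differ from their values at $u_j(x)$ by factors $1+O(r)$. So $\Psi_j-\Psi_k=O(r)$ on the balls in question, and
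\[
M_j(x,r)\le M_k(x,Ar)+O(r)+O(K_\delta/c).
\]
The same holds with $j$ and $k$ exchanged. By dominated convergence,
\begin{equation}\label{overlap}
\limsup_{r\to0}\int_{C_j\cap C_k}|M_j-M_k|\,\eta\le C_1(\delta+K_\delta/c),
\end{equation}
with $C_1$ independent of $\delta$ and $c$.

\subsubsection{Completion of proof}
Let $\{\chi_j\}$ be a partition of unity subordinate to $\{C_j\}$. Since $\sum_jdd^c\chi_j=0$,
\[
0\le\sum_j\int\chi_j(dd^cM_j+\gamma)=\int_C\gamma+\sum_{j,k}\int\chi_k(M_j-M_k)\,dd^c\chi_j .
\]
Let $r\to0$, then $c\to\infty$, then $\delta\to0$. By \eqref{overlap} the double sum tends to zero, and we obtain $\deg u^*\Lambda_m\le N\mu$. Finally let $\mu$ decrease to $\max(0,\mu_{\max}(\Omega_u))$. \qed

\subsection{Proof of Theorem \ref{Arakelov}}
Put $\Gamma_E=\Gamma$ if $E=W$, and otherwise define $\Gamma_E$ by adjunction. Fix $m$. Choose $u:C\to E$ by Lemma \ref{CP}, with $u(C)\not\subset\Sigma_m$.

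If $E=W$, we may assume $u(C)\subset W^{snc}$. Then $u$ is admissible and $\Omega_u\subset\Omega_u(W,\Gamma)$.

If $E\subset B$, we may assume that $u(C)$ meets only points of the two types in Section \ref{Local}. After a finite cover of $C$, the map $u$ lifts to the cyclic charts, so it is admissible. The residue along $E$ gives an exact sequence
\[
0\to\mathcal K\to\Omega_u\to\cO_C\to0 .
\]
We claim that $\mathcal K\subset\Omega_u(E,\Gamma_E)$. At a point of type (1), both are generated by $dz_2/z_2,dz_3,\dots,dz_d$. At a point of type (2), $E$ has coordinates $w=z_2^q,z_3,\dots,z_d$, and $\mathcal K$ is generated by
\[
dz_2=\tfrac1qw^{-(1-1/q)}dw,\quad dz_3,\ \dots,\ dz_d .
\]
The claim follows because the coefficient of $\{w=0\}$ in $\Gamma_E$ is at least $1-1/q$.

The degree of a subsheaf of a nef bundle on a curve is at most the degree of the bundle. So in both cases
\[
\max(0,\mu_{\max}(\Omega_u))\le\deg u^*(K_E+\Gamma_E).
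\]
As $u_*[C]$ is a positive multiple of $H^{e-1}$, Proposition \ref{Curve} gives
\[
\Lambda_m|_E\cdot H^{e-1}\le N_m\,(K_W+\Gamma)|_E\cdot H^{e-1}.
\]
Divide by $m^\nu$, let $m\to\infty$, and apply Proposition \ref{Estimates}(1). \qed

\section{Birational geometry}\label{Birational}

In this section $(Y,\Gamma)$ is a projective lc pair with a family over it, and $\varphi:Y\dashrightarrow\SP$ is the moduli map.

\begin{theorem}\label{Descent}
Let $g:Y\to Z$ be a contraction onto a projective variety with $K_Y+\Gamma\sim_{\bQ,Z}0$. Then $\varphi=\varphi_Z\circ g$ for a morphism $\varphi_Z:Z\to\SP$. In particular, taking $Z=Y$, the map $\varphi$ is a morphism.
\end{theorem}

\begin{theorem}\label{Positivity}\
\begin{enumerate}
\item $K_Y+\Gamma$ is nef if and only if it is $\varphi$-nef.
\item $K_Y+\Gamma$ is ample if and only if it is $\varphi$-ample.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{Descent}}
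Embed $\SP$ in projective space by a multiple of $\lambda$. For a normal model $W$ of $Y$, let $S_W$ be the closure of the preimage of a general hyperplane, taken where $\varphi$ is defined. It is an effective divisor whose class is a positive multiple of $\lambda_W$. The map $\varphi$ is regular outside $S_W$, since the affine coordinates on the complement of the hyperplane have no poles there.

If $Z$ is a point, apply Theorem \ref{Arakelov} to a dlt modification $W$, with $E=W$. We get $S_W=0$, so $\varphi$ is constant. If $Y$ and $Z$ are curves there is nothing to prove. So assume $\dim Y\ge2$ and $\dim Z\ge1$, and fix a closed point $z\in Z$.

\subsubsection{Creating an lc center over $z$}
Suppose no lc center of $(Y,\Gamma)$ lies in $g^{-1}(z)$. Let $c>0$ be the log canonical threshold of the ideal $\mathfrak m_z\cO_Y$. Let $\Theta_1,\dots,\Theta_k$, with $k>c$, be general members of a linear system on $Z$ with base ideal $\mathfrak m_z$. Then $(Y,\Gamma+\frac ck\sum g^*\Theta_i)$ is lc, has an lc center in $g^{-1}(z)$, and still satisfies the hypotheses. So we may assume that $(Y,\Gamma)$ has such a center.

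\subsubsection{Making the fiber a boundary divisor}
Choose a dlt modification $(W_0,\Gamma_0)$ on which the sum $E_0$ of the components of $\fl{\Gamma_0}$ mapping to $z$ is nonzero. We have $K_{W_0}+\Gamma_0-E_0\sim_{\bQ,Z}-E_0$, which is trivial on the generic fiber. By Section \ref{Birkar}, a minimal model program for this divisor over $Z$ ends with a model $W_1$ on which $-E_1$ is nef over $Z$. Here $E_1$ and $\Gamma_1$ denote the transforms of $E_0$ and $\Gamma_0$. The pair $(W_1,\Gamma_1)$ is crepant to $(W_0,\Gamma_0)$, hence lc.

On a common resolution, the pullback of $-E_0$ is the pullback of $-E_1$ plus an effective divisor. Hence $E_1\ne0$. The fiber of $W_1$ over $z$ is connected. If it were larger than $\Supp E_1$, it would contain a curve meeting $E_1$ positively, which is impossible. So the fiber is $\Supp E_1$.

Let $(W,\Gamma_W)$ be a dlt modification of $(W_1,\Gamma_1)$. Its fiber $W_z$ is the support of the pullback of $E_1$, and so is a union of components of $\fl{\Gamma_W}$. Every divisor of $W$ outside $\fl{\Gamma_W}$ is a divisor of $Y$ outside $\fl{\Gamma}$. Thus we have a family over $(W,\Gamma_W)$.

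\subsubsection{Completion of proof}
Let $E$ be a component of $W_z$. Then $(K_W+\Gamma_W)|_E\sim_\bQ0$, so by Theorem \ref{Arakelov} the restriction $S_W|_E$ has degree at most zero. But $S_W$ is effective and $\bQ$-Cartier, and does not contain $E$. Hence $S_W\cap E=\emptyset$.

So $\varphi$ is regular near $W_z$, and $\varphi(W_z)$ misses a general hyperplane. As $W_z$ is connected and projective, $\varphi(W_z)$ is a point. Since $W\to Z$ is a contraction, $\varphi$ factors through a morphism on a neighborhood of $z$. These morphisms agree on overlaps, and together they define $\varphi_Z$. \qed

\subsection{Proof of Theorem \ref{Positivity}}
Put $L=K_Y+\Gamma$ and $\lambda_Y=\varphi^*\lambda$. Only the ``if'' statements need proof.

\subsubsection{$L$ is nef}
Suppose $L$ is $\varphi$-nef but not nef. By the cone and contraction theorems for lc pairs \cite[Theorem 1.1]{Fuj11}, there is a contraction $g:Y\to Z$, not an isomorphism, such that $-L$ is $g$-ample. For $A$ sufficiently ample on $Z$, choose a general effective $\Delta\sim_\bQ g^*A-L$ such that $(Y,\Gamma+\Delta)$ is lc. By Theorem \ref{Descent}, $\varphi$ factors through $g$. So $\varphi$ contracts an $L$-negative curve, a contradiction. This proves (1).

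\subsubsection{$L$ is big on every lc center}
Now suppose $L$ is $\varphi$-ample. It is nef by (1), and $L+t\lambda_Y$ is ample for large $t$. Hence $A_\epsilon=L+\epsilon\lambda_Y$ is ample for all rational $\epsilon>0$.

Let $T$ be $Y$ or an lc center, of dimension $k\ge1$. Choose a dlt modification $(W,\Gamma_W)$, and let $E$ be either $W$ or a component of $\fl{\Gamma_W}$, mapping onto $T$. Let $H$ be ample on $E$, and apply Theorem \ref{Arakelov} to the polarization $A_\epsilon|_E+sH$. Products of more than $k$ classes pulled back from $T$ vanish. So as $s\to0$, the terms of order $s^{\dim E-k}$ give
\[
\lambda_Y\cdot A_\epsilon^{k-1}\cdot T\le\nu(\nu+1)v\;L\cdot A_\epsilon^{k-1}\cdot T .
\]
The numbers $L^j\cdot\lambda_Y^{k-j}\cdot T$ are nonnegative and not all zero. Let $j$ be the largest index for which this number is positive. If $j<k$, the left side above is at least a positive constant times $\epsilon^{k-1-j}$, while the right side is $O(\epsilon^{k-j})$. This is impossible for small $\epsilon$. Hence $L^k\cdot T>0$.

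\subsubsection{Completion of proof}
By Section \ref{Fujino}, $L$ is semiample. Let $g:Y\to Z$ be the contraction it defines. By Theorem \ref{Descent}, $\varphi$ factors through $g$. Then the ample class $A_\epsilon$ is trivial on the fibers of $g$. So $g$ is an isomorphism and $L$ is ample. \qed

\section{Log canonical compactifications}

\subsection{Definitions}
Let $U$ be a smooth quasi-projective variety. By a \emph{compactification} we mean a normal projective variety $Y$ containing $U$ as an open subset. We write $B_Y$ for the reduced divisorial part of $Y\setminus U$.

We call $Y$ the \emph{log canonical compactification} if $(Y,B_Y)$ is lc and $K_Y+B_Y$ is ample. It is then the Proj of the log canonical ring of $U$, and so is unique. A morphism of compactifications $Y\to\oU$ is the \emph{log canonical modification} of $\oU$ if $(Y,B_Y)$ is lc and $K_Y+B_Y$ is ample over $\oU$.

Suppose $U$ carries a log smooth stable family with quasi-finite moduli map. Its \emph{stable pair compactification} $\oU$ is the normalization of $\overline{\varphi(U)}\subset\SP$ in the function field of $U$. It contains $U$ by Zariski's main theorem.

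\subsection{Moduli of stable pairs}

\begin{theorem}\label{Compactifications}
Let $U$ and $\oU$ be as above.
\begin{enumerate}
\item If $Y$ is a compactification with $(Y,B_Y)$ lc, then the identity of $U$ extends to a morphism $Y\to\oU$.
\item A compactification is the log canonical compactification of $U$ if and only if it is the log canonical modification of $\oU$. In particular, if $(\oU,B_{\oU})$ is lc, then $K_{\oU}+B_{\oU}$ is ample.
\item The compactification in \textup{(2)} exists in each of the following cases.
\begin{enumerate}
\item $U$ is affine.
\item $K_{\oU}+B_{\oU}$ is $\bQ$-Cartier.
\item An snc compactification of $U$ has a log canonical model.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
The given family is a family over $(Y,B_Y)$. By Theorem \ref{Descent}, $\varphi$ extends to $Y$, and it factors through $\oU$ because $Y$ is normal. This proves (1). As $\oU\to\SP$ is finite, (2) follows from (1) and Theorem \ref{Positivity}(2).

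For (3), let $Y_0\to\oU$ be a compactification whose boundary $B_0=Y_0\setminus U$ is an snc divisor. It suffices to find a relative log canonical model of $(Y_0,B_0)$ over $\oU$. Such a model is unchanged over $U$, and its boundary is the divisorial part of the complement of $U$. So it is the log canonical modification.

In case (a), start with the closure of $U$ in a projective space and blow up in the boundary. In this way we can choose $Y_0$ with an ample effective divisor $A$ whose support is $B_0$. For small $\epsilon>0$ and a general $A'\sim_\bQ A$, the pair $(Y_0,B_0-\epsilon A+\epsilon A')$ is klt, and its log canonical divisor is $\bQ$-linearly equivalent to $K_{Y_0}+B_0$. The relative model exists by \cite[Theorem 1.2]{BCHM}. Case (b) is \cite[Theorem 1.1]{OX12}.

In case (c), the log canonical ring does not depend on the snc compactification, so $(Y_0,B_0)$ has a log canonical model $(Y,B)$. Every divisor of $Y$ outside $B$ is a divisor of $U$, so we have a family over $(Y,B)$. By Theorem \ref{Descent}, $Y$ maps to $\oU$. Hence it is also the relative log canonical model.
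\end{proof}

\begin{remark}\label{Existence}
The variety $U$ is of log general type \cite[Theorem A]{WW23}, so (c) is equivalent to finite generation of its log canonical ring. Existence of minimal models and abundance for lc pairs have recently been announced in all dimensions \cite{OAI26}. Granting these, (c) always holds. We do not use them.
\end{remark}

\begin{remark}[Change of coefficients]
The space $\oU$ depends on the coefficients of $D$. By (2), its log canonical modification does not, as long as the family stays stable with quasi-finite moduli map. So the log canonical compactification dominates the stable pair compactifications for all these coefficients at once.
\end{remark}

\subsection{Moduli of hyperplane arrangements}

\begin{theorem}\label{Arrangements}
Let $2\le r\le n-2$.
\begin{enumerate}
\item The log canonical compactification $\oM^{lc}(r,n)$ exists, and it is the log canonical modification of the normalization of $\oM^m(r,n)$.
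\item The universal arrangement extends to a flat family of stable hyperplane arrangements over $\oM^{lc}(r,n)$. The identity of $M(r,n)$ extends to a morphism from $\oM^{lc}(r,n)$ to every GIT quotient of $(\bP^{r-1})^n$ by $\mathrm{PGL}_r$ which compactifies $M(r,n)$.
\item The statements in \textup{(2)} also hold for every compactification $Y$ of $M(r,n)$ with $(Y,B_Y)$ lc.
\end{enumerate}
\end{theorem}

\begin{proof}
Fixing the first $r+1$ hyperplanes identifies $M(r,n)$ with the complement of a hypersurface in affine space. So it is smooth and affine. The pairs $(\bP^{r-1},\sum H_i)$ form a log smooth stable family over it.

By \cite[Theorem 1.1]{HKT06}, this family extends to a stable family over $\oM^m(r,n)$, and the resulting map to $\SP$ is injective, hence finite. So the normalization of $\oM^m(r,n)$ is the stable pair compactification of $M(r,n)$. Now (1) follows from Theorem \ref{Compactifications}. For (2) and (3), pull back the family along the morphism of Theorem \ref{Compactifications}(1), and recall that the Chow quotient maps to the GIT quotients \cite{Kap93}.
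\end{proof}

\begin{remark}
The boundaries of the GIT quotients have arbitrarily singular strata, by Mn\"ev's theorem. Keel and Tevelev observed that a morphism as in (2) would give a canonical partial resolution of all of them \cite[\S1]{KT06}. Theorem \ref{Arrangements} provides this resolution. It also shows that the $\psi$-classes of \cite{Sch20} pull back to $\oM^{lc}(r,n)$, where their top intersection numbers are the same as on $\oM^m(r,n)$.
\end{remark}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bir12]{Bir12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem[CL22]{CL22} D. Corey and D. Luber, \emph{The Grassmannian of 3-planes in $\bC^8$ is sch\"on}, arXiv:2206.14993.

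\bibitem[CMZ26]{CMZ26} S. Casalaina-Martin and S. Zhjeqi, \emph{Moduli spaces of snc klt KSBA stable pairs are naturally of log general type}, arXiv:2607.15203.

\bibitem[Cor21]{Cor21} D. Corey, \emph{Initial degenerations of Grassmannians}, Selecta Math. 27 (2021).

\bibitem[CP19]{CP19} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[dJO97]{dJO97} A. J. de Jong and F. Oort, \emph{On extending families of curves}, J. Algebraic Geom. 6 (1997).

\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. RIMS 47 (2011).

\bibitem[Fuj16]{Fuj16} O. Fujino, \emph{Basepoint-free theorem of Reid--Fukuda type for quasi-log schemes}, Publ. RIMS 52 (2016).

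\bibitem[Ful98]{Ful98} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[HKT06]{HKT06} P. Hacking, S. Keel and J. Tevelev, \emph{Compactification of the moduli space of hyperplane arrangements}, J. Algebraic Geom. 15 (2006).

\bibitem[HKT09]{HKT09} P. Hacking, S. Keel and J. Tevelev, \emph{Stable pair, tropical, and log canonical compactifications of moduli spaces of del Pezzo surfaces}, Invent. Math. 178 (2009).

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Kap93]{Kap93} M. Kapranov, \emph{Chow quotients of Grassmannians I}, Adv. Soviet Math. 16 (1993).

\bibitem[KK10]{KK10} S. Kebekus and S. Kov\'acs, \emph{The structure of surfaces and threefolds mapping to the moduli stack of canonically polarized varieties}, Duke Math. J. 155 (2010).

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

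\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KT06]{KT06} S. Keel and J. Tevelev, \emph{Geometry of Chow quotients of Grassmannians}, Duke Math. J. 134 (2006); arXiv:math/0401159.

\bibitem[Lux08]{Lux08} M. Luxton, \emph{The log canonical compactification of the moduli space of six lines in $\bP^2$}, Ph.D. thesis, Univ. of Texas at Austin, 2008.

\bibitem[LZ17]{LZ17} S. Lu and D.-Q. Zhang, \emph{Positivity criteria for log canonical divisors and hyperbolicity}, J. Reine Angew. Math. 726 (2017).

\bibitem[MVZ06]{MVZ06} M. M\"oller, E. Viehweg and K. Zuo, \emph{Special families of curves, of abelian varieties, and of certain minimal manifolds over curves}, in Global aspects of complex geometry, Springer, 2006.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Log abundance in characteristic zero} and \emph{Minimal models and Mori fibre spaces for generalized log canonical $\bQ$-pairs}, preprints, github.com/openai/math, 2026.

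\bibitem[OX12]{OX12} Y. Odaka and C. Xu, \emph{Log-canonical models of singular pairs and its applications}, Math. Res. Lett. 19 (2012).

\bibitem[PS17]{PS17} M. Popa and C. Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. 208 (2017).

\bibitem[PX17]{PX17} Zs. Patakfalvi and C. Xu, \emph{Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. 4 (2017).

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sch20]{Sch20} N. Schock, \emph{Intersection theory of the stable pair compactification of the moduli space of six lines in the plane}, arXiv:2009.06056.

\bibitem[She26]{She26} J. Shentu, \emph{Arakelov inequality for families of pairs}, arXiv:2605.24323.

\bibitem[Sho93]{Sho93} V. V. Shokurov, \emph{3-fold log flips}, Russian Acad. Sci. Izv. Math. 40 (1993).

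\bibitem[Sva19]{Sva19} R. Svaldi, \emph{Hyperbolicity for log canonical pairs and the cone theorem}, Selecta Math. 25 (2019).

\bibitem[VZ02]{VZ02} E. Viehweg and K. Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[WW23]{WW23} C. Wei and L. Wu, \emph{Hyperbolicity for log smooth families with maximal variation}, Int. Math. Res. Not. (2023); arXiv:1811.07466.

\end{thebibliography}

\end{document}
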